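\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Mb}{\overline{M}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\pf}{\noindent{\bf Proof:}\ }
\newcommand{\epf}{\hfill$\blacksquare$\medskip}

\begin{document}

\centerline{\Large\bf The slope of the moduli space of curves}
\vskip 2mm
\centerline{\Large\bf and vertex operator algebras}
\vskip 7mm
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\bf Abstract.} We prove that the slope of the moduli space of stable curves of genus $g$ is at most $50/\log g$ for all large $g$. This disproves the weak slope conjecture, which would have implied that the partition functions of the moonshine module are determined in every genus by its character.

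\setcounter{section}{-1}
\section{\normalsize Introduction}

Let $f$ be a holomorphic modular form of weight $w$ for $SL(2,\mathbb Z)$. If $f$ vanishes at the cusp to order greater than $w/12$, then $f=0$. A count of zeros of this kind, for Jacobi forms, is the last step in the rigidity and vanishing theorem of Dong, Liu and Ma \cite{DLM}. The same count shows that a strongly rational holomorphic vertex operator algebra $V$ with central charge $24$ and $V_1=0$ has the character of the moonshine module $V^\natural$ of \cite{FLM}.

The work \cite{DLM} was motivated by the search for a geometric explanation of moonshine. One approach is to replace the elliptic curve by a curve of genus $g$. Let $\Mb_g$ be the moduli space of stable curves, $\lambda$ the Hodge class and $\delta=\delta_0+\cdots+\delta_{[g/2]}$ the boundary. A strongly rational holomorphic vertex operator algebra $V$ of central charge $c$ has a partition function $Z_g(V)$, which is a Teichm\"uller modular form of weight $c/2$, that is, a section of $(c/2)\lambda$. Its $n$-th Taylor coefficient along a boundary divisor is a sum over the states of weight $n$ (see \cite{Co}, and also \cite{Wi}, \cite{GV}). In this setting the number $12$ is replaced by the {\em slope}
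$$s_g=\inf\{a\ :\ a\lambda-\delta\ \hbox{ is big on }\Mb_g\}.$$
Equivalently, $s_g$ is the infimum of $a/\min_i b_i$ over the effective divisors $a\lambda-\sum b_i\delta_i$ with all $b_i>0$. A form of weight $w$ vanishing on the whole boundary to order greater than $w/s_g$ is zero.

Codogni \cite{Co} related this number to the conjectured uniqueness of $V^\natural$. Suppose that $c=24$ and $V_1=0$, and that $g$ is the first genus with $Z_g(V)\ne Z_g(V^\natural)$. The difference has weight $12$ and vanishes twice on the boundary, so $s_g\le6$. If $s_g>6$ in every genus, then $V$ and $V^\natural$ have the same partition functions.

The slope has been much studied for its own sake. Harris and Morrison \cite{HMo} conjectured that $s_g\ge6+12/(g+1)$, the slope of the Brill-Noether divisors of \cite{HMu}, \cite{EH}. Farkas and Popa \cite{FP} gave a counterexample, and Farkas \cite{F} gave infinitely many. To our knowledge every divisor found so far has slope greater than $6$. The assertion that the $s_g$ are bounded below by $6$, or at least by a positive constant, is known as the weak slope conjecture; see \cite{CFM} for a survey of the question. The known lower bounds have order $1/g$, for example Pandharipande's bound $60/(g+4)$ \cite{P}.

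In this paper we show that $s_g$ tends to zero. So the count of zeros in genus one has no analogue which is uniform in the genus, and the uniqueness of $V^\natural$ cannot be obtained from a lower bound for the slope.

The proof counts sections, as Tai \cite{T} did for Siegel modular forms. Let $\kappa=12\lambda-\delta$. The volume of $\kappa$ is a Weil-Petersson volume, and its growth is known from the work of Mirzakhani \cite{Mi}. We compare the rate at which the volume of $\kappa-t\delta_0$ decreases with the volume of almost the same class in genus $g-1$. Iterating this comparison through many genera produces a factorial, which shows that the volume cannot reach zero at a bounded value of $t$. The argument was suggested by the theorem of Mirzakhani and Petri \cite{MP} that a positive proportion of hyperbolic surfaces of large genus have no closed geodesic below a given length. That theorem is not used.

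Our forms have large weight and are not explicit. We do not find a form of weight $12$ vanishing twice on the boundary, and the uniqueness of $V^\natural$ is neither proved nor disproved here.

Section 1 collects the facts we need on volumes of divisors and on the moduli spaces, and proves an inequality for volumes on the universal curve. Section 2 contains the main theorem, its proof and the consequence for partition functions.

\section{\normalsize Volumes of divisors and moduli of curves}

All varieties are irreducible, projective and defined over $\mathbb C$.

\subsection{\normalsize Volumes of divisors}

The volume of a $\Q$-Cartier divisor $L$ on a variety $X$ of dimension $n$ is
$$\vol(L)=\limsup_{m}\ \frac{n!\,h^0(X,mL)}{m^n},$$
where $m$ runs over sufficiently divisible integers. We use the following standard properties (cf. \cite[\S2.2, \S11.4]{La}).

\medskip
(1) The volume extends to a continuous function, homogeneous of degree $n$, on real numerical classes. It is positive exactly on the big classes, and equals $L^n$ if $L$ is nef.

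(2) Adding a pseudo-effective class does not decrease the volume.

(3) If $f$ is surjective and generically finite of degree $m$, then $\vol(f^*L)=m\vol(L)$.

(4) The function $\vol^{1/n}$ is concave on the big cone.
\medskip

We also use the theorem of Boucksom, Favre and Jonsson \cite{BFJ}. On a smooth variety the volume is of class $C^1$ on the big cone. Its derivative at $L$ in the direction of a prime divisor $F$ is $n$ times the restricted volume of $L$ along $F$, and is therefore at most $n\vol(L|_F)$.

\begin{lem}\label{slice}
Let $X$ be normal of dimension $n\ge2$, and let $E$ be a $\Q$-Cartier prime divisor on $X$. For a real class $L$ and $a\le b$,
\begin{equation}
\vol(L-aE)-\vol(L-bE)\le n\int_a^b\vol\big((L-tE)|_E\big)\,dt.
\end{equation}
\end{lem}

\pf Let $\mu$ be a resolution of $X$. Write $\mu^*E=E'+\sum e_jF_j$, where $E'$ is the strict transform, the $F_j$ are exceptional and $e_j\ge0$. A class pulled back from $X$ has volume zero on $F_j$, because $\dim\mu(F_j)<\dim F_j$. Its volume on $E'$ equals its volume on $E$. So wherever $L-tE$ is big, the theorem of \cite{BFJ} gives
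$$-\frac{d}{dt}\vol(L-tE)\le n\vol\big((L-tE)|_E\big).$$
The set of such $t$ is an open half-line, and the volume is continuous and vanishes outside it. The lemma follows by integration. \epf

\begin{lem}\label{norm}
Let $f:Y\to B$ be a finite surjective morphism of degree $m$ between normal varieties, with $B$ $\Q$-factorial. For a $\Q$-Cartier divisor $N$ on $Y$,
\begin{equation}
\vol(N)\le m\,\vol\Big(\frac1m f_*N\Big).
\end{equation}
\end{lem}

\pf We may assume that $N$ is big. Let $Z$ be the normalization of $B$ in the Galois closure of the function field of $Y$, with Galois group $G$. Let $r:Z\to Y$ be the natural map and $p=f\circ r$. Then
$$\frac1{|G|}\sum_{\sigma\in G}\sigma^*r^*N=p^*\Big(\frac1mf_*N\Big).$$
By (3), each $\sigma^*r^*N$ has volume $(|G|/m)\vol(N)$, and the right side has volume $|G|\vol(f_*N/m)$. Now apply (4). \epf

\subsection{\normalsize Tautological classes}

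Let $\Mb_{h,n}$ be the coarse moduli space of stable $n$-pointed curves of genus $h$. It is normal and $\Q$-factorial, of dimension $3h-3+n$. We identify its rational divisor classes with those of the moduli stack. Integrals are taken on the stack; for $h\ge3$ they agree with those on the coarse space. The formulas below can be found in \cite{AC} and \cite{ACG}.

Let $\psi_1,\dots,\psi_n$ be the cotangent classes, which are nef. Let $\delta_0$ be the class of the divisor $\Delta_0$ of curves with a non-separating node. Let
$$\pi:\Mb_{h,n+1}\to\Mb_{h,n}$$
forget the last point, and let $D_1,\dots,D_n$ be its canonical sections. The class $\psi_{n+1}$ has degree $2h-2+n$ on the general fiber, and $\kappa=\pi_*(\psi_{n+1}^2)$ is ample. We have
\begin{equation}\label{forget}
\kappa=\pi^*\kappa+\psi_{n+1},\quad \delta_0=\pi^*\delta_0,\quad \psi_i=\pi^*\psi_i+D_i,\quad \psi_{n+1}\cdot D_i=0
\end{equation}
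for $1\le i\le n$. On $\Mb_g$ the class $\lambda$ is big and nef, and $\kappa=12\lambda-\delta$.

For $h\ge3$, the map $\xi:\Mb_{h,2}\to\Mb_{h+1}$ which glues the two marked points is finite of degree $2$ onto $\Delta_0$. It satisfies
\begin{equation}\label{glue}
\xi^*\kappa=\kappa,\qquad \xi^*\delta_0=\delta_0-\psi_1-\psi_2+B.
\end{equation}
Here $B$ is the effective divisor of curves with a node separating the two marked points.

We need three further published results. By Wolpert \cite{Wo}, the Weil-Petersson volume of the moduli space is
$$v_{h,n}=\frac{(2\pi^2)^{d}}{d!}\int_{\Mb_{h,n}}\kappa^{d},\qquad d=3h-3+n.$$

\begin{thm}[Mirzakhani \cite{Mi}]\label{mir}
For fixed $n\ge0$, as $h\to\infty$,
$$\frac{v_{h,n+1}}{2h\,v_{h,n}}\to4\pi^2,\qquad \frac{v_{h+1,n}}{v_{h,n+2}}\to1.$$
\end{thm}

\begin{thm}[Pandharipande \cite{P}]\label{pan}
Let $i\ge1$. On $\Mb_{i,1}$ one has $I_i:=\int\psi_1^{3i-2}=1/(24^i\,i!)$, and
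$$\int\delta_0\,\psi_1^{3i-3}=12i\,I_i,\qquad \int\lambda\,\psi_1^{3i-3}=\frac{i(i+4)}5\,I_i.$$
\end{thm}

\begin{thm}[Moriwaki \cite{Mo}]\label{mor}
The class
$$\mu_g=(8g+4)\lambda-g\delta_0-\sum_{i=1}^{[g/2]}4i(g-i)\delta_i$$
on $\Mb_g$ is weakly positive over $M_g$. In particular it is pseudo-effective.
\end{thm}

The next proposition bounds a volume on the universal curve by a single volume on the base. Over a base of dimension one it is closely related to Zhang's upper bound for the essential minimum \cite{Zh}.

\begin{prop}\label{fiber}
Let $h\ge3$, $d=3h-3+n$, $\chi=2h-2+n$ and $\psi=\psi_{n+1}$. Let $L$ be a real class on $\Mb_{h,n+1}$ of degree $e\ge0$ on the general fiber of $\pi$. Then
\begin{equation}
\vol(L)\le(d+1)\,e\ \vol\Big(\frac1\chi\,\pi_*(L\cdot\psi)\Big).
\end{equation}
\end{prop}

\pf By continuity we may assume that $L$ is rational. For rational $0<\epsilon<1$ put
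$$H=\psi+\epsilon\,\pi^*\kappa=(1-\epsilon)\psi+\epsilon\kappa.$$
This class is ample and has degree $\chi$ on the general fiber. Choose $k$ such that $kH$ is $d+1$ times a very ample divisor, and let $Y$ be a general member of $|kH|$. By Bertini's theorems $Y$ is a normal prime divisor. Containing a given curve imposes at least $d+2$ conditions on a member of $|kH|$, while the components of the fibers of $\pi$ move in families of dimension at most $d$. So $Y$ contains no such component, and $Y\to\Mb_{h,n}$ is finite of degree $k\chi$.

The class $L-(e/\chi)H$ has degree zero on the general fiber, so its volume is zero. Lemma \ref{slice}, applied with $E=Y$ and the substitution $s=kt$, gives
$$\vol(L)\le\frac{d+1}k\int_0^{e/\chi}\vol\big((L-sH)|_Y\big)\,ds.$$
By Lemma \ref{norm}, for rational $s$ and hence for all $s$,
$$\vol\big((L-sH)|_Y\big)\le k\chi\,\vol\Big(\frac1\chi\,\pi_*\big((L-sH)\cdot H\big)\Big).$$
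We combine these inequalities and let $\epsilon\to0$. This gives
$$\vol(L)\le(d+1)\chi\int_0^{e/\chi}\vol\Big(\frac1\chi\,\pi_*(L\cdot\psi)-\frac s\chi\,\kappa\Big)\,ds.$$
Since $\kappa$ is ample, the integrand is largest at $s=0$. \epf

\section{\normalsize Modular forms of small slope}

\subsection{\normalsize The main theorem}

\begin{thm}\label{main}
There is an integer $g_0$ such that, for $g\ge g_0$, the class $a\lambda-\delta$ on $\Mb_g$ is big for every real $a\ge50/\log g$. In particular
\begin{equation}
s_g\le\frac{50}{\log g}\quad\hbox{for }g\ge g_0,\qquad\hbox{and}\qquad\lim_{g\to\infty}s_g=0.
\end{equation}
\end{thm}

\begin{rem}{\rm
Let $g\ge g_0$. By the theorem, $(50/\log g)\lambda-\delta$ is represented by an effective real divisor. Consider a family of stable curves over a complete curve, whose general member lies outside the support of this divisor. Then $\deg\delta\le(50/\log g)\deg\lambda$ for this family, or equivalently
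$$\deg\kappa\ge\Big(12-\frac{50}{\log g}\Big)\deg\lambda.$$}
\end{rem}

\subsection{\normalsize Proof of Theorem \ref{main}}

We first treat the divisor $\Delta_0$. For $g\ge3$ and $t\ge0$ set
\begin{equation}
w_g(t)=\frac{\vol(\kappa-t\delta_0)}{(3g-3)!},
\end{equation}
the volume being taken on $\Mb_g$. This function is continuous and non-increasing. It is positive at $t=0$ since $\kappa$ is ample. It vanishes for large $t$, since then $\kappa^{3g-4}\cdot(\kappa-t\delta_0)<0$. Hence there is a number $0<T_g<\infty$ such that $w_g(t)>0$ exactly when $t<T_g$.

For $h\ge3$ and $t\ge0$ we also set
\begin{equation}
\varphi_h(t)=\frac{(h-1)t}{h+t}.
\end{equation}
This function is nonnegative and increasing, and
\begin{equation}\label{phi}
t-\frac{t(1+t)}h\le\varphi_h(t)\le t,\qquad
\frac{\varphi_h(t)}{1+\varphi_h(t)}=\frac{h-1}h\cdot\frac t{1+t}.
\end{equation}

\begin{lem}\label{rec}
For $h\ge3$ and $0\le a\le b$,
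\begin{equation}\label{recursion}
w_{h+1}(a)-w_{h+1}(b)\le2h^2\int_a^b(1+t)^2e^{3(1+t)}\,w_h(\varphi_h(t))\,dt.
\end{equation}
\end{lem}

\pf The space $\Mb_{h+1}$ has dimension $3h$, and $\xi$ has degree $2$ onto $\Delta_0$. By Lemma \ref{slice} and (\ref{glue}),
\begin{equation}\label{step0}
(3h)!\,\big(w_{h+1}(a)-w_{h+1}(b)\big)\le\frac{3h}2\int_a^b\vol(L_2)\,dt,
\end{equation}
where $L_2=\kappa-t\delta_0+t\psi_1+t\psi_2$ on $\Mb_{h,2}$. Here we have added the effective class $tB$ to $\xi^*(\kappa-t\delta_0)$. We now apply Proposition \ref{fiber} twice.

First we forget the second point. By (\ref{forget}),
$$L_2=\pi^*(\kappa-t\delta_0+t\psi_1)+(1+t)\psi_2+tD_1.$$
Its degree on the general fiber is $(2h-1)(1+t)+t\le2h(1+t)$. Since $\psi_2\cdot D_1=0$,
$$\frac{\pi_*(L_2\cdot\psi_2)}{2h-1}=(1+\alpha)\kappa-t\delta_0+t\psi_1=:L_1,\qquad \alpha=\frac{1+t}{2h-1}.$$
Therefore
\begin{equation}\label{step1}
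\vol(L_2)\le(3h-1)\cdot2h(1+t)\,\vol(L_1).
\end{equation}

Next we forget the first point. We have
$$L_1=\pi^*\big((1+\alpha)\kappa-t\delta_0\big)+(1+\alpha+t)\psi_1,\qquad 1+\alpha+t=\frac{2h(1+t)}{2h-1}.$$
Its degree on the general fiber is again at most $2h(1+t)$, and
$$\frac{\pi_*(L_1\cdot\psi_1)}{2h-2}=(1+\beta)\kappa-t\delta_0=:L_0,\qquad
\beta=\alpha+\frac{1+\alpha+t}{2h-2}=\frac{1+t}{h-1}.$$
Therefore
\begin{equation}\label{step2}
\vol(L_1)\le(3h-2)\cdot2h(1+t)\,\vol(L_0).
\end{equation}

Finally $t/(1+\beta)=\varphi_h(t)$, so by homogeneity
\begin{equation}\label{step3}
\frac{\vol(L_0)}{(3h-3)!}=(1+\beta)^{3h-3}\,w_h(\varphi_h(t))\le e^{3(1+t)}\,w_h(\varphi_h(t)).
\end{equation}
The inequalities (\ref{step0})--(\ref{step3}) together give (\ref{recursion}). \epf

The first consequence is that $T_g$ increases slowly with the genus.

\begin{lem}\label{slow}
Put $z_h=T_h/(1+T_h)$. Then $z_{h+1}\le\frac h{h-1}\,z_h$ for $h\ge3$.
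\end{lem}

\pf Suppose that $\varphi_h(T_{h+1})>T_h$. Choose $0\le a<T_{h+1}$ with $\varphi_h(a)>T_h$, and take $b=T_{h+1}$ in (\ref{recursion}). The integrand vanishes, so $w_{h+1}(a)=0$. This contradicts $a<T_{h+1}$. Hence $\varphi_h(T_{h+1})\le T_h$, and the second formula in (\ref{phi}) gives the result. \epf

\begin{lem}\label{large}
For all sufficiently large $g$ we have $1+T_g>\frac3{10}\log g$.
\end{lem}

\pf We have $w_h(0)=v_{h,0}/(2\pi^2)^{3h-3}$. By Theorem \ref{mir},
$$\frac{w_{h+1}(0)}{h^2\,w_h(0)}\longrightarrow\frac{(8\pi^2)^2}{(2\pi^2)^3}=\frac8{\pi^2}.$$
So if $g$ is large enough, then
\begin{equation}\label{ratio}
w_{h+1}(0)\ge\frac23\,h^2\,w_h(0)\qquad\hbox{for all }h\ge g.
\end{equation}

Put $\tau=\frac3{10}\log g$ and suppose that $T_g\le\tau-1$, so that $z_g\le1-1/\tau$. Set
$$k=\Big[\frac{g-1}{\tau(\tau+1)}\Big],\qquad \eta=\frac{\tau(\tau+1)}g,\qquad A=3(1+\tau)^2e^{3(1+\tau)}.$$
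For $0\le j\le k$, Lemma \ref{slow} gives
$$z_{g+j}\le\frac{g+j-1}{g-1}\,z_g\le1-\frac1\tau+\frac1{\tau(\tau+1)}=\frac\tau{\tau+1}.$$
Thus $T_{g+j}\le\tau$, that is, $w_{g+j}(\tau)=0$ for $0\le j\le k$.

Let $u_h(t)=w_h(t)/w_h(0)$, so that $0\le u_h\le1$. By (\ref{recursion}) with $b=\tau$, and by (\ref{ratio}),
\begin{equation}\label{volterra}
u_{h+1}(a)\le A\int_a^\tau u_h(\varphi_h(t))\,dt\qquad(g\le h<g+k,\ \ 0\le a\le\tau).
\end{equation}
We claim that for $0\le j\le k$ and $0\le a\le\tau$,
\begin{equation}\label{factorial}
u_{g+j}(a)\le\frac{A^j\,(\tau+j\eta-a)^j}{j!}.
\end{equation}
This is clear for $j=0$. Assume it for some $j<k$. For $0\le t\le\tau$, the number $\varphi_{g+j}(t)$ lies in $[0,\tau]$ and is at least $t-\eta$, by (\ref{phi}). So (\ref{volterra}) gives
$$u_{g+j+1}(a)\le\frac{A^{j+1}}{j!}\int_a^\tau\big(\tau+(j+1)\eta-t\big)^j\,dt
\le\frac{A^{j+1}\big(\tau+(j+1)\eta-a\big)^{j+1}}{(j+1)!}.$$
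This proves the claim.

Take $j=k$ and $a=0$ in (\ref{factorial}). Since $k\eta\le1$ and $k!\ge(k/e)^k$, we obtain
$$1=u_{g+k}(0)\le\Big(\frac{e\,A\,(\tau+1)}k\Big)^k.$$
But $A(\tau+1)=O(g^{9/10}\log^3g)$, while $k$ has order $g/\log^2g$. This is impossible for large $g$. \epf

It remains to deal with the other boundary divisors. Comparing their coefficients with that of $\delta_0$ by restriction to the boundary is a method used in \cite{FP}.

\begin{lem}\label{other}
Let $g\ge3$ and let $b\ge4$ be rational. If $\kappa-(b-1)\delta_0$ is big on $\Mb_g$, then $14\lambda-b\delta$ is pseudo-effective.
\end{lem}

\pf Choose an effective $\Q$-divisor in the class
$$\kappa-(b-1)\delta_0=12\lambda-b\delta_0-\sum_{i\ge1}\delta_i,$$
and remove its boundary components. We get an effective $\Q$-divisor $D$ containing no boundary divisor, with class
$$12\lambda-\sum_{i\ge0}b_i\delta_i,\qquad b_0\ge b,\quad b_i\ge1.$$

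Fix $1\le i\le g/2$. Let $\rho:\Mb_{i,1}\to\Mb_g$ attach a fixed general smooth pointed curve of genus $g-i$. The image of $\rho$ is not contained in $D$, so $\rho^*D$ is effective. We have
$$\rho^*\lambda=\lambda,\qquad\rho^*\delta_0=\delta_0,\qquad\rho^*\delta_i=-\psi_1,$$
and $\rho^*\delta_l$ is effective or zero for the remaining $l$. Hence $12\lambda-b_0\delta_0+b_i\psi_1$ is effective on $\Mb_{i,1}$. Its intersection with $\psi_1^{3i-3}$ is nonnegative, because $\psi_1$ is nef. By Theorem \ref{pan} this says that
\begin{equation}
b_i\ge12i\Big(b_0-\frac{i+4}5\Big).
\end{equation}
If $i\le4b-4$, it follows that $b_i\ge12ib/5\ge b$.

Now consider the class $D+\mu_g/(6g)$, which is pseudo-effective by Theorem \ref{mor}. Write it as $a'\lambda-\sum b_i'\delta_i$. Then
$$a'=12+\frac{8g+4}{6g}\le14,$$
and $b_i'\ge b_i$ for all $i$. For $i>4b-4$ we have
$$b_i'\ge\frac{2i(g-i)}{3g}\ge\frac i3>\frac{4b-4}3\ge b.$$
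So $b_i'\ge b$ for all $i\ge0$. Adding nonnegative multiples of $\lambda$ and of the $\delta_i$ gives the lemma. \epf

{\bf Proof of Theorem \ref{main}}: Let $g$ be large, and choose a rational number $b\ge4$ with
$$\frac{29}{100}\log g\le b\le\frac3{10}\log g.$$
By Lemma \ref{large} we have $b-1<T_g$, so $\kappa-(b-1)\delta_0$ is big. By Lemma \ref{other} the class $(14/b)\lambda-\delta$ is pseudo-effective, and $14/b<50/\log g$. For $a\ge50/\log g$, the class $a\lambda-\delta$ is the sum of this class and a positive multiple of the big class $\lambda$. It is therefore big. \epf

We now return to vertex operator algebras. Let $V$ be strongly rational and holomorphic, of central charge $24m$ with $m\ge1$. The partition function of $V^{\otimes k}$ is $Z_g(V)^k$, a form of weight $12mk$ \cite{Co}. In genus one it is the only form of this weight with its expansion to order $mk+1$ at the cusp. So it is determined by the states of weight at most $mk$. In large genus no fixed multiple of $mk$ is enough.

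\begin{thm}
Let $N$ be a positive integer, and let $g\ge g_0$ satisfy $\log g\ge25N/6$. There is $\epsilon>0$ with the following property. For all sufficiently large and divisible $k$, the Teichm\"uller modular forms of genus $g$ and weight $12mk$ which agree with $Z_g(V^{\otimes k})$ to order $Nmk$ along every boundary divisor form an affine space of dimension at least $\epsilon k^{3g-3}$.
\end{thm}

\pf This space is a translate of $H^0\big(\Mb_g,\,mk(12\lambda-N\delta)\big)$. Since $12/N\ge50/\log g$, the class $12\lambda-N\delta$ is big by Theorem \ref{main}. \epf

\begin{thebibliography}{HMu}

\bibitem[AC]{AC} E. Arbarello and M. Cornalba, Calculating cohomology groups of moduli spaces of curves via algebraic geometry, {\em Publ. Math. IH\'ES} {\bf 88} (1998), 97--127.

\bibitem[ACG]{ACG} E. Arbarello, M. Cornalba and P. Griffiths, {\em Geometry of Algebraic Curves II}, Springer, 2011.

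\bibitem[BFJ]{BFJ} S. Boucksom, C. Favre and M. Jonsson, Differentiability of volumes of divisors and a problem of Teissier, {\em J. Algebraic Geom.} {\bf 18} (2009), 279--308.

\bibitem[CFM]{CFM} D. Chen, G. Farkas and I. Morrison, Effective divisors on moduli spaces of curves and abelian varieties, {\em Clay Math. Proc.} {\bf 18} (2013), 131--169.

\bibitem[Co]{Co} G. Codogni, Vertex algebras and Teichm\"uller modular forms, arXiv:1901.03079.

\bibitem[DLM]{DLM} C. Dong, K. Liu and X. Ma, Elliptic genus and vertex operator algebras, arXiv:math/0201135.

\bibitem[EH]{EH} D. Eisenbud and J. Harris, The Kodaira dimension of the moduli space of curves of genus $\ge23$, {\em Invent. Math.} {\bf 90} (1987), 359--387.

\bibitem[F]{F} G. Farkas, Koszul divisors on moduli spaces of curves, {\em Amer. J. Math.} {\bf 131} (2009), 819--867.

\bibitem[FP]{FP} G. Farkas and M. Popa, Effective divisors on $\Mb_g$, curves on $K3$ surfaces, and the slope conjecture, {\em J. Algebraic Geom.} {\bf 14} (2005), 241--267.

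\bibitem[FLM]{FLM} I. Frenkel, J. Lepowsky and A. Meurman, {\em Vertex Operator Algebras and the Monster}, Academic Press, 1988.

\bibitem[GV]{GV} M. Gaberdiel and R. Volpato, Higher genus partition functions of meromorphic conformal field theories, {\em JHEP} {\bf 06} (2009), 048.

\bibitem[HMo]{HMo} J. Harris and I. Morrison, Slopes of effective divisors on the moduli space of stable curves, {\em Invent. Math.} {\bf 99} (1990), 321--355.

\bibitem[HMu]{HMu} J. Harris and D. Mumford, On the Kodaira dimension of the moduli space of curves, {\em Invent. Math.} {\bf 67} (1982), 23--86.

\bibitem[La]{La} R. Lazarsfeld, {\em Positivity in Algebraic Geometry I, II}, Springer, 2004.

\bibitem[Mi]{Mi} M. Mirzakhani, Growth of Weil-Petersson volumes and random hyperbolic surfaces of large genus, {\em J. Differential Geom.} {\bf 94} (2013), 267--300.

\bibitem[MP]{MP} M. Mirzakhani and B. Petri, Lengths of closed geodesics on random surfaces of large genus, {\em Comment. Math. Helv.} {\bf 94} (2019), 869--889.

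\bibitem[Mo]{Mo} A. Moriwaki, Relative Bogomolov's inequality and the cone of positive divisors on the moduli space of stable curves, {\em J. Amer. Math. Soc.} {\bf 11} (1998), 569--600.

\bibitem[P]{P} R. Pandharipande, Descendent bounds for effective divisors on $\Mb_g$, {\em J. Algebraic Geom.} {\bf 21} (2012), 299--303.

\bibitem[T]{T} Y.-S. Tai, On the Kodaira dimension of the moduli space of abelian varieties, {\em Invent. Math.} {\bf 68} (1982), 425--439.

\bibitem[Wi]{Wi} E. Witten, Three-dimensional gravity revisited, arXiv:0706.3359.

\bibitem[Wo]{Wo} S. Wolpert, On the homology of the moduli space of stable curves, {\em Ann. of Math.} {\bf 118} (1983), 491--523.

\bibitem[Zh]{Zh} S. Zhang, Positive line bundles on arithmetic varieties, {\em J. Amer. Math. Soc.} {\bf 8} (1995), 187--221.

\end{thebibliography}

\end{document}
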